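# Homotopic rotation speed, conjugacy classes and distortion for surface homeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Militon's conjecture for closed orientable surfaces: a homeomorphism isotopic to the identity is a distortion element if and only if it is non-spreading. We deduce it from a comparison between rotation sets and conjugacy classes: the least displacement that can be reached by conjugating a homeomorphism is, up to a constant factor, the largest speed in its rotation set. In particular:

– in genus at least 2, the conjugates of a homeomorphism accumulate on the identity if and only if its homotopic rotation set is trivial;

– on the torus, the conjugates of any pseudo-rotation, resonant or not, accumulate on a translation.

**Contents.** 1. Introduction. 2. Speeds and almost invariant maps. 3. Three families of sections. 4. Removing intersections. 5. Construction of the conjugacy. 6. Distortion.

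## 1. Introduction

The rotation number of a circle homeomorphism is an asymptotic quantity, but in suitable coordinates it can almost be read on one iterate. Indeed, the average of the first $n$ iterates of a lift is again a homeomorphism, and it conjugates the map to one that is close to a rotation.

On a surface, such an average is in general not injective. This paper shows how to repair it, and uses the resulting conjugacies to characterise the distortion elements of the group $\mathrm{Homeo}_0(S)$ of homeomorphisms isotopic to the identity.

### Distortion elements

An element $f$ of a group is *distorted* if it belongs to a finitely generated subgroup in which its word length satisfies $|f^n|/n\to0$. Elements of finite order count as distorted.

Let $S$ be a closed orientable surface and $\tilde f$ a lift of $f\in\mathrm{Homeo}_0(S)$ to the universal cover $\tilde S$. Let $d_n$ be the diameter of the image under $\tilde f^n$ of a compact fundamental domain. One says that $f$ is *non-spreading* if $d_n/n\to0$. Here are the closest earlier results.

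- **Distortion.**
  - Every element of $\mathrm{Homeo}_0(\mathbb S^2)$ is distorted [CF].
  - For diffeomorphisms of surfaces, distortion strongly constrains the invariant measures [FH].
  - Militon [Mi] proved that distorted elements of $\mathrm{Homeo}_0(S)$ are non-spreading, and that $f$ is distorted as soon as $d_n\log d_n/n\to0$. He conjectured that every non-spreading homeomorphism is distorted. See [MR] for the related large scale geometry of $\mathrm{Homeo}_0(S)$.
- **Conjugacy classes.**
  - Kwapisz [Kw] built dynamical tilings of the torus from the position of the rotation set. They show that the conjugates of a totally irrational pseudo-rotation accumulate on a translation.
  - The analogue for irrational pseudo-rotations of the closed annulus is in [BCLP].

The logarithm in Militon's theorem is a real restriction. If orbits spiral towards an essential circle of fixed points, $d_n/n$ can tend to $0$ as slowly as one wishes.

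### Homotopic rotation sets

From now on $S$ has genus at least 1. It carries a hyperbolic metric, or the flat metric of $\mathbb R^2/\mathbb Z^2$. Let $\Gamma$ be the deck group, and $\mathcal G$ the group of homeomorphisms of $\tilde S$ that commute with $\Gamma$. Each element of $\mathcal G$ lifts an element of $\mathrm{Homeo}_0(S)$. In genus at least 2, each $f\in \mathrm{Homeo}_0(S)$ has exactly one lift $\tilde f\in\mathcal G$.

On the torus we use the rotation set of [MZ]. In higher genus we use the one introduced by Guihéneuf and Militon [GM]. A triple $(\alpha,\beta,v)$, with $\alpha\ne\beta$ in $\partial\mathbb H^2$ and $v>0$, is a rotation vector of $f$ if there are points $x_k$ and times $n_k\to\infty$ such that $x_k\to\alpha$, $\tilde f^{n_k}(x_k)\to\beta$, and the projections of these two points on the geodesic $(\alpha,\beta)$ are at distance $(v+o(1))n_k$. The number $v$ is its *speed*. The rotation set is *trivial* if there is no such triple.

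Let $\tau\in\mathcal G$ be an isometry. It is the identity in higher genus, and an arbitrary translation on the torus. Set
$$D_\tau(\tilde f)=\max_x d(\tilde fx,\tau x),\qquad v_\tau(\tilde f)=\lim_{n\to\infty}\frac1n D_{\tau^n}(\tilde f^n).$$
The limit exists by subadditivity. In higher genus it is the largest speed of a rotation vector (Proposition 2.1). On the torus it is the radius of the smallest disc that contains the rotation set and is centred at the vector of $\tau$.

### Review of the results

**Theorem A.** *There is a constant $C=C(S)$ such that, for all $\tilde f$ and $\tau$ as above,*
$$v_\tau(\tilde f)\ \le\ \inf_{H\in\mathcal G}D_\tau(H\tilde fH^{-1})\ \le\ C\,v_\tau(\tilde f).$$

Together with [CF] for the sphere, the next statement proves Militon's conjecture for all closed orientable surfaces.

**Theorem B.** *For $f\in\mathrm{Homeo}_0(S)$, the following are equivalent.*

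1. *$f$ is distorted in $\mathrm{Homeo}_0(S)$.*
2. *$f$ is non-spreading.*
3. *The homotopic rotation set of $f$ is trivial (on the torus: the rotation set is a point).*
4. *The closure of the conjugacy class of $f$ in $\mathrm{Homeo}_0(S)$ contains the identity (on the torus: a translation).*

As in [GM], rotation in higher genus can be compared with rotation on a torus, but homology forgets part of it, and one must also record how lifted curves cross in the hyperbolic plane. This is unavoidable here. A twist isotopic to the identity, supported near an essential separating curve, has no homological rotation, and yet it spreads.

We average the iterates of $f$, as Bochi and Navas do for cocycles of isometries [BN], and compose with a branched covering $S\to\mathbb T^2$. This gives three families of sections of the suspension flow (Section 3). Each intersection curve of two sections receives a *label*, which records its homotopy class. We then remove all superfluous intersections while keeping the labels (Section 4). The resulting pattern provides the conjugacy (Section 5).

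The use of three sections and of stepped surfaces is due to Kwapisz, and the torus case of Theorem A is close to his work. Removing product regions between surfaces is a classical technique, see [HS]. The passage from conjugacies to distortion (Section 6) adapts tricks from [CF, Av, Mi]. To our knowledge, the labelled surgery is new, as are both theorems in higher genus and the sufficiency of condition 2 on the torus.

### Some open questions

1. Can one take $C=1$ in Theorem A?
2. We do not treat non-orientable surfaces or surfaces with boundary. Does Theorem A extend to them?
3. If $f$ preserves area, can the conjugacies be chosen to preserve area?

## 2. Speeds and almost invariant maps

In this section we identify $v_\tau$ and carry out the averaging. The first statement is needed only for condition 3 of Theorem B.

**Proposition 2.1.** *In genus at least 2, $v_{\mathrm{Id}}(\tilde f)$ is the largest speed of a rotation vector of $f$. It vanishes if and only if the rotation set is trivial.*

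*Proof.* Projections on geodesics are 1-Lipschitz, so no speed exceeds $v=v_{\mathrm{Id}}(\tilde f)$.

Suppose $v>0$. The maximal growth rate of a continuous subadditive cocycle on a compact space is attained by an ergodic measure [Sc]. So there is an ergodic measure for which $d(x,\tilde f^nx)/n\to v$ almost everywhere. By [GGL], for an ergodic measure of speed $v>0$, almost every $x$ has a unit speed geodesic $c$ with $d(\tilde f^nx,c(nv))=o(|n|)$ as $n\to\pm\infty$. Taking $x_k=\tilde f^{-k}x$ and $n_k=2k$ shows that $(c(-\infty),c(+\infty),v)$ is a rotation vector. ∎

**Lemma 2.2.** *For every $v'>v_\tau(\tilde f)$, there is a smooth $\Gamma$-equivariant map $b:\tilde S\to\tilde S$ such that $\max_x d(b(\tilde fx),\tau b(x))<v'$.*

*Proof.* In a Hadamard manifold, the barycentre of $n$ points commutes with isometries and is $\frac1n$-Lipschitz in each point [St]. Let $u(x)$ be the barycentre of the points $\tau^{-k}\tilde f^kx$, for $0\le k<n$. Then $\tau^{-1}u(\tilde fx)$ is the barycentre of the same points for $1\le k\le n$. Hence
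$$d(u(\tilde fx),\tau u(x))\le \tfrac1n D_{\tau^n}(\tilde f^n).$$
Take $n$ large, and approximate $u$ by a smooth equivariant map. ∎

We will also use two classical facts about a closed surface. Diffeomorphisms are dense among homeomorphisms. For any finite open cover $O_1,\dots,O_r$, every homeomorphism close enough to the identity is a product of $r$ homeomorphisms supported respectively in $O_1,\dots,O_r$ (*fragmentation*, [EK]).

## 3. Three families of sections

This section sets up the objects used to prove the upper bound in Theorem A. Both $v_\tau$ and $D_\tau$ are 1-Lipschitz in $\tau$, so on the torus we may assume that $\tau$ is a rational translation. We fix $v'>v_\tau(\tilde f)$.

### 3.1. Two suspensions

Let $\Lambda=\Gamma\times\langle\sigma\rangle\simeq\Gamma\times\mathbb Z$. Let $N$ and $N^0$ be two copies of $\tilde S\times\mathbb R$. The group $\Gamma$ acts on their first factor, and
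$$\sigma(x,t)=(\tilde f^{-1}x,t+1)\ \text{ on }N,\qquad \sigma(x,t)=(\tau^{-1}x,t+1)\ \text{ on }N^0.$$
Both actions of $\Lambda$ are free, proper and cocompact. The *shadow* of a subset is its projection to $\tilde S$.

Let $\mathbb E=\{z\in\mathbb R^3: z_1+z_2+z_3=0\}$. We choose a map $p:S\to\mathbb E/(\mathbb E\cap\mathbb Z^3)$ as follows. If $S$ is the torus, $p$ is a linear isomorphism. Otherwise, $p$ is a branched double covering, of the form $(r,\vartheta)\mapsto(r,2\vartheta)$ near its finitely many branch points, and a local diffeomorphism elsewhere. Let $h:\tilde S\to\mathbb E$ be a lift of $p$. There is $L=L(S)$ such that $h$ multiplies the length of any path by a factor in $[1/L,L]$.

Choose a positive integer $K$ such that the constant vector $K(h\circ\tau-h)$ is integral, and such that distinct branch values of $Kh$ are at distance more than 2. There are arbitrarily large such $K$. Set $M=\lfloor16LKv'\rfloor+1$. For a parameter $\theta\in\mathbb R^3$, define the branched covering
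$$\xi:N^0\to\mathbb R^3,\qquad \xi(x,t)=Mt\,(1,1,1)+Kh(x)+\theta .$$
There is a homomorphism $\chi:\Lambda\to\mathbb Z^3$ with $\xi\circ\lambda=\xi+\chi(\lambda)$. The sum $\chi_1+\chi_2+\chi_3$ vanishes on $\Gamma$ and equals $3M$ on $\sigma$.

We only consider parameters $\theta$ for which no branch value of $\xi$ has two integer coordinates. This excludes a null set.

### 3.2. Systems of sheets

**Definition 3.1.** A *system* in $N$ or $N^0$ is a locally finite collection of *sheets* $P_{i,k}$, where $i\in\{1,2,3\}$ is the *family* and $k\in\mathbb Z$. Each sheet $P$ is the graph of a continuous function $\varphi_P:\tilde S\to\mathbb R$. We require the following.

- **(S1)** $P_{i,k}$ lies strictly below $P_{i,k+1}$, and $\lambda P_{i,k}=P_{i,k+\chi_i(\lambda)}$ for all $\lambda\in\Lambda$.
- **(S2)** If two distinct sheets $P,Q$ meet above $x$, then $\varphi_Q-\varphi_P$ is one coordinate of a topological chart near $x$. If three distinct sheets $P,Q,R$ have a common point above $x$, then $(\varphi_Q-\varphi_P,\varphi_R-\varphi_P)$ is a chart near $x$.

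A *double curve* is a component of the intersection of two sheets, and a *triple point* is a point on three sheets. There are finitely many $\Lambda$-orbits of each. A double curve is either a circle, or a line on which its stabiliser acts cocompactly.

Let $X$ be the union of the double curves. Its *vertices* are the triple points, and its *edges* are the components of the rest. An edge contained in $P_{i,k}\cap P_{j,l}$ lies between two consecutive sheets $P_{r,m}$ and $P_{r,m+1}$ of the remaining family. We say that it has *level* $k+l+m$. Levels are preserved by $\Gamma$, and $\sigma$ raises them by $3M$. Let $X_n$ be the union of the closed edges of level $n$, and let $Y_n$ be the shadow of $X_n\cup X_{n+1}$.

**Lemma 3.2.** *The projection $X_n\cup X_{n+1}\to Y_n$ is injective.*

*Proof.* Let $\nu(x,t)=\sum_i\max\{k:\varphi_{P_{i,k}}(x)\le t\}$. This function is non-decreasing in $t$. It jumps from $n-2$ to $n$ on an edge of level $n$. At an endpoint of such an edge, it jumps from $n-3$ to $n$ or from $n-2$ to $n+1$. So at each point of $X_n\cup X_{n+1}$ it passes from a value less than $n$ to a value at least $n$. This happens only once on each vertical line. ∎

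The sets $\{\xi_i=k\}$ form a system in $N^0$, which we call the *model*. Its objects carry a superscript $0$, and $P^0$ denotes the model sheet with the same indices as $P$.

**Lemma 3.3.**

1. *A model double curve is a line, and it meets each sheet of the remaining family exactly once. Its stabiliser is infinite cyclic, and each nontrivial element of the stabiliser shifts that family.*
2. *The graph $Y^0_n$ is connected, and the components of its complement are bounded discs. The graph $X^0$ is connected.*
3. *The components of the complement of the shadow of $X_n^0$ have diameter at most $4L/K$.*

*Proof.* A line of $\mathbb R^3$ on which two coordinates are integers avoids the branch values of $\xi$. So each component of its preimage maps homeomorphically onto it. This gives 1.

Project the edges of the cubical lattice to $\mathbb E$ along $(1,1,1)$. The edges of level $n$ give a tiling by regular hexagons of diameter less than 2. Those of levels $n$ and $n+1$ together give a tiling by rhombi that refines it. The shadows in the statement are the preimages of these graphs under $Kh$, up to a translation of $\mathbb E$.

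Each hexagon contains at most one branch value, and this value is off the edges of the rhombi. So the components of the preimage of a tile are discs, and lifting segments bounds their diameter by $4L/K$. This gives 3 and the assertions on $Y_n^0$. By Lemma 3.2, each $X_n^0\cup X_{n+1}^0$ is connected, hence so is $X^0$. ∎

### 3.3. Labels

**Definition 3.4.** A *labelling* of a system in $N$ assigns to each double curve $c\subset P\cap Q$ a model double curve $\ell(c)\subset P^0\cap Q^0$. It must be $\Lambda$-equivariant, and the labels of the three double curves through any triple point $z$ must have a common point, denoted $\ell(z)$.

If $z$ lies on $c$ and on the third sheet $R$, then $\ell(z)$ is the unique point of $\ell(c)\cap R^0$. Conversely, $\ell(z)$ determines the labels of the three curves through $z$.

**Proposition 3.5.** *For almost every $\theta$, there is a labelled system in $N$.*

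*Proof.* We construct an equivariant map $U:N\to N^0$ and pull back the model. Some care is needed because $f$ is not smooth.

Take $b$ from Lemma 2.2. Choose $\delta>0$ such that $b$ varies by less than $v'/4$ on sets of diameter at most $3\delta$. Cover $S$ by three open sets, each of which is the interior of a finite union of disjoint closed discs of diameter less than $\delta$. By density of diffeomorphisms and fragmentation,
$$\tilde f=f_0\,k_3k_2k_1,$$
where $f_0\in\mathcal G$ is a diffeomorphism and $k_j\in\mathcal G$ is supported in the lifts of the discs of the $j$-th set. Write $a_0=\mathrm{Id}$ and $a_j=k_j\cdots k_1$.

For $j=1,2,3$, modify $b$ near these discs to get a smooth equivariant map $b_j$ that is constant on each of them and is $v'/4$-close to $b$. Then $b_j\circ k_j=b_j$. Set
$$u_0=b,\qquad u_{j/4}=b_j\circ a_j\quad(j=1,2,3),\qquad u_1=\tau^{-1}\circ b\circ\tilde f.$$
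Two consecutive maps in this list are at distance less than $2v'$. Moreover, for $0\le j\le3$, both $u_{j/4}$ and $u_{(j+1)/4}$ are smooth in the coordinate $a_j(x)$.

Interpolate between consecutive maps along geodesics, with a smooth time parameter that is constant near the times $j/4$. We can do so with all paths $t\mapsto u_t(x)$ having speed at most $16v'$. Extend to all times by $u_{t+1}=\tau^{-1}u_t\tilde f$. The map $U(x,t)=(u_t(x),t)$ is $\Lambda$-equivariant.

Since $M>16LKv'$, each $\xi_i\circ U$ increases at a rate bounded away from $0$ along vertical lines. So the sets $\{\xi_i\circ U=k\}$ are graphs of continuous functions, they are locally finite, and they satisfy (S1).

For $0\le j\le 3$, use the coordinates $(a_j(x),t)$ on the slab $j/4\le t\le(j+1)/4$, and transport them by $\sigma$. They define a smooth structure on the complement in $N$ of finitely many orbits of horizontal discs. For this structure, $U$ and the vertical flow are smooth. The map $U$ is constant on each exceptional disc, so for almost every $\theta$ no sheet meets these discs. The double curves also avoid the points where $\xi$ is not smooth, by our restriction on $\theta$. By Sard's theorem, the sheets are in general position for almost every $\theta$. This gives (S2).

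Finally, label a double curve by the model double curve that contains its image under $U$. ∎

We fix such a $\theta$. The map $U$ will not be used again: only the labels are kept.

## 4. Removing intersections

The aim of this section is to show that a labelled system can be made to intersect exactly as the model does.

**Proposition 4.1.** *There is a labelled system in $N$ in which all double curves are lines, and in which $\ell$ is a bijection both on double curves and on triple points.*

We first describe a move that simplifies a system, and then study a system that cannot be simplified.

### 4.1. Pockets

Let $P$ be a sheet and $\mathcal K$ a set of one or two sheets. Suppose that $P$ and the members of $\mathcal K$ belong to distinct families, which we call *active*. Put $m=\min_{Q\in\mathcal K}\varphi_Q$, and let $E$ be a component of $\{\varphi_P<m\}$. The associated *region* is
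$$W=\{(x,t):x\in E,\ \varphi_P(x)<t<m(x)\}.$$
Its *floor* and its *roof* are the graphs of $\varphi_P$ and of $m$ over $\overline E$. Its *rim* is their intersection. Its *ridges* are the components of the intersection of the roof with the double curves formed by the two families that do not contain $P$.

**Definition 4.2.** The region $W$ is a *pocket* if it meets no sheet of an active family, $\overline W$ is compact modulo its stabiliser, and all its ridges are compact.

By (S2), a ridge of a pocket is either a circle or an arc joining two triple points of the rim.

**Lemma 4.3.** *A region that meets finitely many sheets of the active families contains a region, with the same active families, that meets none of them.*

*Proof.* Suppose that such a sheet $T$ meets $W$ above a point $x$. Among $P$ and the members of $\mathcal K$, replace by $T$ the one that is in the family of $T$. Take the component containing $x$ of the new set $\{\varphi_P<m\}$. The new region is contained in $W$ and does not meet $T$. Repeat. ∎

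**Lemma 4.4.** *Let $W$ be a pocket of a labelled system. There is a labelled system whose triple points are those of the first one, except for those on the translates of the rim.*

*If $\mathcal K$ has one element and the rim has no triple point, the double curves change as follows, modulo $\Lambda$. Those contained in the floor, including the rim, disappear. One circle is added for each ridge.*

*Proof.* The charts of (S2) give three facts.

- Near a point of $\partial E$, the set $\{\varphi_P<m\}$ is a half-plane or a quadrant. So $\overline E$ has a closed neighbourhood $V$ such that $\varphi_P>m$ on $V\setminus\overline E$. We take $V$ invariant under the stabiliser of $W$ and compact modulo this group.
- A sheet of an active family, other than $P$ and the members of $\mathcal K$, misses $\overline W$. Otherwise it would enter $W$.
- Distinct translates of $W$ have disjoint closures. Indeed, they are distinct components of the complement of the active families. Near a point of its closure, a translate is the part lying above the family of $P$ and below the other active families, and this determines it.

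For $\eta>0$, let $Z_\eta=\{(x,t):x\in V,\ \varphi_P(x)\le t\le m(x)+\eta\}$. These sets decrease to $\overline W$ as $\eta\to0$. So for small $\eta$, the shadow of $Z_\eta$ misses $\partial V$, distinct translates of $Z_\eta$ are disjoint, and $Z_\eta$ meets no sheet of an active family other than $P$ and the members of $\mathcal K$.

Replace $\varphi_P$ on $V$ by
$$\varphi'=\max(\varphi_P,\ m+\eta),$$
and make the same change equivariantly. Property (S1) persists.

*The new intersections.* Call *new* the part of the modified sheet that lies over $V$ and on which $\varphi'=m+\eta$. It contains no triple point. If $\mathcal K=\{Q\}$, it meets no sheet of the family of $Q$. If $\mathcal K=\{Q,R\}$, it meets no sheet other than $Q$ and $R$, and $\varphi_Q=\varphi_R=m+\eta$ is impossible.

The new part meets a sheet $T$ where $\varphi_T=\varphi_Q+\eta$, with $Q\in\mathcal K$ realising the minimum $m$. Near a ridge, $\varphi_T-\varphi_Q$ is a local coordinate. By compactness, for small $\eta$ these intersections are curves parallel to the ridges, with one curve for each ridge when $\mathcal K$ has one element.

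Such a curve can only end near a triple point of the rim. There, in the chart $(s,r)=(\varphi_Q-\varphi_P,\ \varphi_T-\varphi_P)$, we have near the curve
$$\varphi_T-\varphi'=r-\max(0,s+\eta).$$
This function and $s$ form a chart, so (S2) persists. The formula also describes the new double curve. It follows the old curve of $P\cap T$ towards the triple point, and then turns to follow the ridge.

*The labels.* Let $z,z'$ be the two ends of a ridge. They lie on one double curve $c$, and both lie on $P$. Hence
$$\ell(z)=\ell(c)\cap P^0=\ell(z').$$
So the old curves of $P\cap T$ through $z$ and through $z'$ have the same label. Therefore a double curve of the modified system is made of new arcs and of old arcs that all carry the same label. We give it that label.

A double curve that contains no old arc is a circle without triple points. Its stabiliser is trivial, because $\Lambda$ is torsion-free, so we can label these circles equivariantly in any way. The compatibility condition at the remaining triple points is unchanged. ∎

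When $\mathcal K=\{Q\}$, reversing the vertical direction gives a symmetric move. It lowers $Q$ just under the floor.

### 4.2. Minimal systems

*Proof of Proposition 4.1.* By Proposition 3.5, labelled systems exist. Choose one that minimises, in lexicographic order, the pair
$$(\text{number of orbits of triple points},\ \text{number of orbits of double curves}).$$
By Lemma 4.4, no pocket has a triple point on its rim.

**Claim 4.5.** *Every double curve is a line.*

*Proof.* Suppose that $P\cap Q$ contains a circle. Its shadow encloses a bounded component of $\{\varphi_P\ne\varphi_Q\}$. By Lemma 4.3, we obtain a bounded pocket with two active families. Its rim has no triple point, so the remaining family meets its floor and its roof in circles only.

If the roof carries no more of these circles than the floor, apply Lemma 4.4. Otherwise apply the symmetric move. In both cases the triple points are unchanged, the rim disappears, and the number of the other double curves does not increase. This contradicts minimality. ∎

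The stabiliser of a double curve $c$ is now a nontrivial subgroup of the stabiliser of $\ell(c)$. By Lemma 3.3, it shifts the remaining family. So for each sheet $R$ of that family,

$(*)$ *one end of $c$ lies above $R$, and the other end lies below $R$.*

**Claim 4.6.** *Distinct double curves have distinct labels.*

*Proof.* Suppose that two curves $c,c'\subset P\cap Q$ have the same label. Their stabilisers are nontrivial subgroups of one infinite cyclic group, so some $\lambda\neq1$ preserves both. This element preserves every sheet in the families of $P$ and $Q$, and it shifts the third family.

Since $\lambda$ preserves the graph $P$, it acts freely and properly on $\tilde S$, preserving orientation. The quotient is an open annulus. The shadows of $c$ and $c'$ project to disjoint essential simple closed curves, which bound a compact annulus $A$.

The preimage of $A$ contains a component of $\{\varphi_P\neq\varphi_Q\}$. The associated region meets finitely many sheets of the two active families. Lemma 4.3 gives a region $W$ inside it that meets none.

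The rim of $W$ consists of double curves whose shadows project to closed curves in $A$. These closed curves are essential by Claim 4.5. So the rim consists of $\lambda$-invariant lines, $W$ is $\lambda$-invariant, and $\overline W/\langle\lambda\rangle$ is compact. A non-compact ridge would be invariant under a power of $\lambda$. This is impossible, because a ridge lies on a sheet of the third family.

Thus $W$ is a pocket. By $(*)$ its rim contains triple points, a contradiction. ∎

**Claim 4.7.** *Distinct triple points have distinct labels.*

*Proof.* Suppose that exactly $n\ge2$ triple points have a given label. The number $n$ is finite, because there are finitely many orbits of triple points and $\Lambda$ acts freely on $N^0$. These points lie on the same three sheets $P,Q,R$. By Claim 4.6, they also lie on the same three double curves. Conversely, every point of $P\cap Q\cap R$ on one of these three curves has the given label.

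On each of the three curves, keep the part that lies on or below the third sheet, and take shadows. We obtain an embedded graph $G\subset\tilde S$. On $G$, the minimum of $\varphi_P,\varphi_Q,\varphi_R$ is attained at least twice.

By (S2), $G$ has $n$ vertices, each of degree 3. By $(*)$, it has exactly three unbounded edges. So it has $(3n-3)/2$ bounded edges. This exceeds $n-1$, so $G$ contains a cycle.

Inside this cycle there is a bounded component of the set where the minimum is attained only once. After renaming the sheets, it is a component of $\{\varphi_P<\min(\varphi_Q,\varphi_R)\}$. Lemma 4.3 gives a bounded pocket with three active families. If its rim had no triple point, it would consist of compact double curves, contrary to Claim 4.5. So the rim has a triple point, a contradiction. ∎

It remains to prove that $\ell$ is onto. First, there is at least one double curve. Indeed, Lemma 3.3 gives an element of $\Lambda$ that preserves $P_{1,0}$ and shifts the second family, so $P_{1,0}$ cannot lie between two sheets of that family.

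If $c$ is a double curve, then by $(*)$ every vertex on $\ell(c)$ is the label of a triple point. So every model double curve that meets $\ell(c)$ is a label. Since $X^0$ is connected, all model double curves and all model triple points are labels. ∎

## 5. Construction of the conjugacy

In this section we use the system given by Proposition 4.1 to prove Theorem A.

Each double curve meets each sheet of the remaining family exactly once, hence in the order of the indices or in the reverse order. So the labelling is induced by a $\Lambda$-equivariant isomorphism of graphs $\Phi:X\to X^0$, which preserves levels. We realise $\Phi$ as an equivariant homeomorphism.

The graph $(X_n\cup X_{n+1})/\Gamma$ is finite. By Lemma 3.2, $Y_n/\Gamma$ is therefore an embedded graph in $S$, and $\Phi$ induces a $\Gamma$-equivariant homeomorphism $\Phi_n:Y_n\to Y_n^0$.

**Lemma 5.1.** *The map $\Phi_n$ extends to an element $H_n$ of $\mathcal G$.*

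*Proof.* Consider a triple point on sheets $P_1,P_2,P_3$ of families $1,2,3$. Give it the sign $+$ or $-$ according to whether the chart $(\varphi_{P_1}-\varphi_{P_3},\ \varphi_{P_2}-\varphi_{P_3})$ preserves or reverses orientation.

Each of the six half-edges at this point is specified by a pair of families and by the side of the third sheet on which it lies. The map $\Phi$ respects this description. The cyclic order of the shadows of the six half-edges depends only on the sign, and is reversed when the sign changes.

Orient a double curve $c\subset P\cap Q$ so that $\{\varphi_P<\varphi_Q\}$ is on the left of its shadow. The sign of a triple point on $c$ then records whether $c$ crosses the third sheet upwards or downwards. Since $c$ crosses each of these sheets once, all its triple points have the same sign. Since $X$ is connected, all triple points have the same sign. The same holds in the model.

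So $\Phi_n$ either preserves the cyclic order at every vertex or reverses it at every vertex. It therefore extends to a homeomorphism between regular neighbourhoods of $Y_n/\Gamma$ and $Y_n^0/\Gamma$ in $S$.

By Lemma 3.3, the boundary curves of the second neighbourhood bound discs in its complement. By equivariance, the boundary curves of the first one are null-homotopic, so they bound discs as well. None of these discs contains $Y_n/\Gamma$, because $Y_n$ is connected and $\Gamma$-invariant. So they are the complementary components of the first neighbourhood.

Extend the homeomorphism over these discs, and take the lift that extends $\Phi_n$. This lift commutes with $\Gamma$ on $Y_n$, hence everywhere. ∎

*Proof of Theorem A.* Elements of $\mathcal G$ are at bounded distance from the identity, so $v_\tau$ is invariant under conjugacy. Also $v_\tau\le D_\tau$ by subadditivity. This gives the lower bound.

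For the upper bound, choose $H_0,\dots,H_{3M-1}$ by Lemma 5.1, and set
$$H_{3M}=\tau^{-1}H_0\tilde f .$$
This map extends $\Phi_{3M}$, because $\Phi$ commutes with $\sigma$ and $\sigma$ raises levels by $3M$.

For $0\le n<3M$, the maps $H_n$ and $H_{n+1}$ agree on the shadow of $X_{n+1}$. So $w_n=H_{n+1}H_n^{-1}$ fixes the shadow of $X^0_{n+1}$ pointwise. It preserves orientation, so it preserves each complementary component of this graph. By Lemma 3.3, it moves points by at most $4L/K$. Now
$$\tau^{-1}H_0\tilde fH_0^{-1}=H_{3M}H_0^{-1}=w_{3M-1}\cdots w_0,$$
and therefore
$$D_\tau(H_0\tilde fH_0^{-1})\le\frac{12LM}{K}\le192L^2v'+\frac{12L}{K}.$$
Letting $K\to\infty$ and then $v'\to v_\tau(\tilde f)$ proves the theorem with $C=192L^2$. ∎

## 6. Distortion

This last section deduces Theorem B from Theorem A. We need a lemma that is known in sharper forms [CF, Mi]; we include its short proof.

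**Lemma 6.1.** *Let $(g_k)_{k\ge1}$ be homeomorphisms supported in a smooth closed disc $B\subset S$. There is a finite subset of $\mathrm{Homeo}_0(S)$ for which the word lengths satisfy $|g_k|\le4k+4$.*

*Proof.* Choose closed discs with $B\subset\operatorname{int}B'$ and $B'\subset\operatorname{int}B''$. Identify $\operatorname{int}B'$ radially with the plane, and take a large translation. This gives a homeomorphism $s$, supported in $B'$, such that the discs $s^j(B)$ are disjoint and their diameters tend to $0$. Choose $t$ in the same way for the pair $(B',B'')$.

The products
$$a_k=\prod_{j\ge0}s^jg_ks^{-j},\qquad a=\prod_{k\ge1}t^ka_kt^{-k}$$
are homeomorphisms supported in $B'$ and $B''$ respectively, and $g_k=[a_k,s]$. The map $t^{-k}at^k$ coincides with $a_k$ on $B'$. Hence $g_k=[t^{-k}at^k,s]$, and the set $\{a,s,t\}$ works. ∎

*Proof of Theorem B.* Condition 3 says that $v_\tau(\tilde f)=0$ for some $\tau$. This follows from Proposition 2.1 in higher genus, and from the definitions on the torus.

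$1\Rightarrow2$. This is in [Mi]. In higher genus, $g\mapsto D_{\mathrm{Id}}(\tilde g)$ is subadditive. On the torus, so is the diameter of $\{\tilde gx-x:x\in\mathbb R^2\}$. On a finitely generated subgroup, these functions are bounded by a multiple of the word length. Evaluated at $f^n$, they bound $d_n$ up to multiplicative and additive constants.

$2\Rightarrow3$. In higher genus, $\tilde f$ has a fixed point: otherwise the directions from $x$ to $\tilde fx$ would define a nonvanishing vector field on $S$. Translating this point into the fundamental domain gives $D_{\mathrm{Id}}(\tilde f^n)\le d_n+d_0$. On the torus, $\{\tilde f^nx-x:x\in\mathbb R^2\}$ has diameter at most $d_n+d_0$, and its convex hull contains $n$ times the rotation set. In both cases condition 3 follows.

$3\Rightarrow4$. This is Theorem A.

$4\Rightarrow1$. Cover $S$ by the interiors of $r$ smooth closed discs. By fragmentation, there is an open neighbourhood $\mathcal V$ of the identity whose elements are products of $r$ homeomorphisms, one supported in each disc.

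Let $\bar\tau$ be the identity, or the translation, on which the conjugates of $f$ accumulate. For each $k\ge1$, choose $N_k\ge k^2$ with $\bar\tau^{N_k}\in\mathcal V$. Then choose $h_k\in\mathrm{Homeo}_0(S)$ such that
$$g_k=h_kf^{N_k}h_k^{-1}\in\mathcal V .$$
Applying Lemma 6.1 to each of the $r$ discs gives a finite set for which $|g_k|\le r(4k+4)$.

The neighbourhood $\mathcal V$ generates $\mathrm{Homeo}_0(S)$, so all the $h_k$ lie in a group generated by countably many elements of $\mathcal V$. By Lemma 6.1 again, we can enlarge the finite set so that the group it generates contains $f$ and every $h_k$.

For fixed $k$ and every $n$, we then have
$$|f^{nN_k}|=|h_k^{-1}g_k^nh_k|\le2|h_k|+nr(4k+4).$$
The limit of $|f^n|/n$ exists by subadditivity, so
$$\lim_{n\to\infty}\frac{|f^n|}{n}\le\frac{r(4k+4)}{k^2}\qquad\text{for every }k .$$
Hence this limit is $0$, and $f$ is distorted. ∎
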